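\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[equation]{Example}
\newtheorem{remark}[equation]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\sa}{{\rm sa}}
\newcommand{\her}{{\rm her}}
\newcommand{\GL}{{\rm GL}}
\newcommand{\GLb}{\overline{\rm GL}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cN}{{\mathcal N}}

\title{Gleason's theorem for simple exact $C^*$-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent We show that every quasi-state on a simple unital $C^*$-algebra
other than $M_2(\C)$ is the sum of a bounded linear functional and a
$2$-quasitrace, and is therefore linear if the algebra is exact. The same
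holds for every unital $C^*$-algebra that contains a full matrix cone of a
fixed size. No continuity is assumed.
\end{abstract}

\section{Introduction}

The expectation value of a quantum observable has a direct reason to be
additive only on observables that commute. A positive normalized function on
the self-adjoint part of a unital $C^*$-algebra is called a {\it quasi-state}
if it is linear on every commutative subalgebra.\footnote{The name is also
used for functions that are only required to be linear on singly generated
subalgebras. That weaker notion is not considered here.} Gleason's theorem
\cite{G} says that the quasi-states on $M_n(\C)$ are linear when $n\neq 2$.
The Mackey--Gleason problem for $C^*$-algebras, also called the
quasi-linearity problem, asks for which algebras the same is true
(see \cite{A} and \cite{BW2}).

For von Neumann algebras the answer is known. By the work of Christensen
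\cite{C}, Yeadon \cite{Y}, and Bunce and Wright \cite{BW1}, the only
obstruction is a direct summand of type ${\rm I}_2$. Hamhalter \cite{Ham} has
extended linearity to $AW^*$-algebras of type ${\rm I}_n$, $3\le n<\infty$.
These proofs take place in the lattice of projections, whereas a
$C^*$-algebra may have no projections besides $0$ and $1$. For a general
algebra with no quotient $M_2(\C)$, Bunce and Wright \cite{BW2} showed that a
quasi-state is linear if and only if it is uniformly weakly continuous on the
unit ball. Even norm continuity, however, is not part of the definition.

One class of quasi-states has been studied in depth, namely the normalized
$2$-quasitraces \cite{BH}. Haagerup proved that on exact algebras they are
linear \cite{H2}. A recent preprint \cite{O} shows that they are not linear
in general. The natural form of the problem is thus whether, away from
representations of small dimension, $2$-quasitraces account for all
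nonlinearity.

In this note we prove that they do for every simple unital $C^*$-algebra
other than $M_2(\C)$. In particular Gleason's theorem holds for all simple
unital exact $C^*$-algebras with this one exception (Theorem \ref{simple}).
Nothing is assumed about projections, comparison or continuity. Simplicity is
only used to produce a full matrix cone, and our main result (Theorem
\ref{main}) is stated in that generality. The method is to treat first the
elements that have many orthogonal copies in the algebra. On these, the
failure of a quasi-state to be tracial is given by locally defined
derivations. We glue them to a derivation of the whole algebra into its dual,
which is inner, and then show that a quasi-state is determined by the local
information so obtained. For non-simple algebras without a full matrix cone
we do not settle the problem (see Remark \ref{limits}).

\section{Quasi-linear functionals and unitary comparison}

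Throughout, $A$ is a unital $C^*$-algebra. We write $U_0(A)$ and $\GL_0(A)$
for the identity components of its unitary group and of its group of
invertible elements. The norm closure $\GLb_0(A)$ of the latter is closed
under products. It contains the positive elements, and the elements $1+w$
with $w^2=0$. For $y\ge 0$ we put $\her(y)=\overline{yAy}$, and $[y]$ denotes
the support projection of $y$ in $A^{**}$. We say that $e$ is a {\it unit
for} $k$ if $ek=k$. For $\eps>0$ let $f_\eps$ be the continuous function that
is $0$ on $[0,\eps/2]$, is $1$ on $[\eps,\infty)$, and is affine in between.
Thus $f_{\eps/2}f_\eps=f_\eps$.

Let $B$ be a $C^*$-algebra, not necessarily unital. A {\it quasi-linear
functional} on $B$ is a map $\rho:B_\sa\to\R$ that is linear on the
self-adjoint part of each commutative $C^*$-subalgebra, and for which
$$
\|\rho\|=\sup\{|\rho(h)|:\|h\|\le 1\}<\infty .
$$
It is {\it positive} if $\rho(B_+)\subset[0,\infty)$. For a unitary $g$ we
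put $\rho^g(h)=\rho(ghg^*)$. A {\it quasitrace} is a positive quasi-linear
functional $\tau$ such that $\tau(ww^*)=\tau(w^*w)$ for all $w$. It is a
{\it $2$-quasitrace} if it extends from the corner $B\otimes e_{11}$ to a
quasitrace on $M_2(B)$. If $\ph=\ph_+-\ph_-$ is a bounded hermitian linear
functional we put $|\ph|=\ph_++\ph_-$, and extend it normally to the bidual.

Besides the basic theory of von Neumann algebras \cite{KR}, we shall use the
following results.

\begin{description}
\item[\rm (a)] Every quasi-linear functional on $M_3(\C)$ is linear. This is
Gleason's theorem \cite{G}, applied after adding a multiple of the trace.

\item[\rm (b)] If $S$ is a non-empty bounded subset of the dual of a
$C^*$-algebra, some point of the dual is fixed by all isometries that
preserve $S$ \cite{BGM}. Every bounded derivation $A\to A^*$ is inner
(\cite{H1}, see also \cite{BGM}).

\item[\rm (c)] If a bounded bilinear form $\beta$ on a $C^*$-algebra
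satisfies $\beta(a,b)=0$ whenever $ab=0$, then $\beta(ab,c)=\beta(a,bc)$ for
all $a,b,c$ \cite{ABEV}. We only need the commutative case.

\item[\rm (d)] A $2$-quasitrace $\tau$ on $B$ is order preserving, and
extends to a quasitrace on $M_n(B)$ for every $n$. The function
$d_\tau(y)=\lim_{\eps\to0}\tau(f_\eps(y))$ on $B_+$ is subadditive, and
$d_\tau(y')\le d_\tau(y)$ if $y'\in\her(y)$ (\cite[Chapter II]{BH}, see also
\cite[\S2]{BK}).
\end{description}

Since our functionals are not known to be continuous, we need a way of
turning approximate relations into exact ones.

\begin{lemma}\label{move}
There are absolute constants $\delta,C>0$ with the following properties. Let
$e\in A$ be a positive contraction which is a unit for $k\in A$.
\begin{description}
\item[\rm (1)] If $\|z-1\|<\delta$, there is $g\in U_0(A)$ with $gk\in zeA$
and $\|g-1\|\le C\|z-1\|$.
\item[\rm (2)] If $e'$ is a unit for $e$ and $\|(1-m)e'\|<\delta$, there is
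$g\in U_0(A)$ with $gk\in mA$ and $\|g-1\|\le C\|(1-m)e'\|$.
\end{description}
\end{lemma}

\begin{proof}
(1) For $a\in A$ put $S(a)=(1-e)ae-ea^*(1-e)$, a skew-adjoint element, and
$$
F(a)=\big(1+a-S(a)\big)\exp S(a).
$$
Then $F(0)=1$, the derivative of $F$ at $0$ is the identity, and the second
derivative is bounded on the unit ball by an absolute constant. By the
inverse function theorem $z^{-1}=F(a)$ with $\|a\|\le C'\|z-1\|$, provided
$\delta$ is small enough. Let $g=\exp(-S(a))$. Since $S(a)k=(1-e)ak$, we have
$$
z^{-1}gk=\big(1+a-S(a)\big)k=e(1+a)k .
$$

(2) Apply (1) to $z=1-(1-m)e'$, for which $ze=me$.
\end{proof}

For $y,y'\in A_+$ write $y'\prec y$ if for every $\eps>0$ there is
$g\in U_0(A)$ such that $g(y'-\eps)_+g^*\in\her(y)$. This holds in particular
when $y'\in\her(y)$. It is a unitary form of Cuntz comparison, familiar from
algebras of stable rank one \cite{R1}.

\begin{lemma}\label{prec}
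Let $y\in A_+$.
\begin{description}
\item[\rm (1)] If $y'\prec y$ and $\eps>0$, there are $g\in U_0(A)$ and
$\eta>0$ such that $f_\eta(y)$ is a unit for $g(y'-\eps)_+g^*$.
\item[\rm (2)] The relation $\prec$ is transitive, and $\{y':y'\prec y\}$ is
norm closed.
\item[\rm (3)] $zyz^*\prec y$ for all $z\in\GLb_0(A)$.
\end{description}
\end{lemma}

\begin{proof}
Given $y'$ and $\eps$, put $k=(y'-\eps)_+$, $e=f_\eps(y')$ and
$e'=f_{\eps/2}(y')$.

(1) After conjugating $y'$ we may assume that $(y'-\eps/4)_+$, and hence
$e'$, lies in $\her(y)$. For small $\eta$, Lemma \ref{move}(2) applies to
$m=f_{2\eta}(y)$.

(2) Transitivity follows from (1), because $f_\eta(y)\in\her((y-\eta/2)_+)$.
Suppose that $y_n\to y'$ and $y_n\prec y$. For large $n$, Lemma \ref{move}(2)
applies to $m=f_{\eps/4}(y_n)$. It conjugates $k$ into
$\her((y_n-\eps/8)_+)$, which in turn can be conjugated into $\her(y)$.

(3) Let $\|z-1\|<\delta$. Lemma \ref{move}(1) gives $gk\in zeA$, so that
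$gkg^*\in\her(zy'z^*)$. Thus $y'\prec zy'z^*$ for every $y'\ge0$. By
transitivity this holds for all $z\in\GL_0(A)$. Replacing $y'$ by $zyz^*$ and
$z$ by $z^{-1}$ gives $zyz^*\prec y$, and (2) allows us to pass to the
closure.
\end{proof}

We can now say what has to be done. For a quasi-linear functional $\rho$
define
\begin{equation}\label{omega}
\Delta_\rho(w)=\rho(ww^*)-\rho(w^*w),\qquad
\omega_\rho(v,w)=\frac14\sum_{\lambda^4=1}\lambda\,\Delta_\rho(v+\lambda w^*).
\end{equation}
If $\rho$ is the sum of a linear functional $\ph$ and a quasitrace, then
$\omega_\rho(v,w)=\ph(vw-wv)$, so that $v\mapsto\omega_\rho(v,\cdot)$ is an
inner derivation into the dual. In \S\ref{smatrix} we show that
$\omega_\rho$ has this form on a corner of a large matrix algebra. In
\S\ref{scone} we glue such corners together and deduce the decomposition of
$\rho$. Simple algebras are treated in \S\ref{ssimple}.

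\section{Matrix algebras}\label{smatrix}

Let $D$ be a unital $C^*$-algebra, and let $\xi_1,\xi_2,\dots$ be the
standard basis of the right module of columns over $D$. Two columns are
{\it orthogonal} if $z^*z'=0$. We call $z$ {\it conformal} if $z^*z$ is a
scalar.

\begin{lemma}\label{conformal}
Let $b:D^6\to\R$ satisfy $b(\lambda z)=\lambda b(z)$ for $\lambda\in\R$, and
$|b(z)|\le K\|z\|$. Assume that $b(z+z')=b(z)+b(z')$ whenever $z$ and $z'$ are
conformal and orthogonal. Then
\begin{equation}\label{L}
L(a)=\frac12\sum_\pm b\big(\xi_1a\pm\xi_3(c-a^*a)^{1/2}\big)
\end{equation}
does not depend on the real number $c\ge\|a\|^2$. The map $L:D\to\R$ is real
linear of norm at most $K$, and $L(u)=b(\xi_1u)$ for every unitary $u$.
\end{lemma}

\begin{proof}
View $D^2\subset D^3\subset D^4\subset D^6$ by means of the first
coordinates. Given $T\in D^2$, choose $T'\in D^3$ orthogonal to $T$ such that
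$T^*T+T'^*T'$ is a scalar $c$, and put
$$
G(T)=\tfrac12\big(b(T+T')+b(T-T')\big).
$$
We claim that this does not depend on $T'$. Adding a real multiple of $\xi_4$
to $T'$ does not change the right-hand side. It is therefore enough to
compare two choices in $D^4$ with the same $c$. Let
$W=\xi_5(c-T^*T)^{1/2}$ and $W'=\xi_6(T^*T)^{1/2}$. The columns $T\pm T'$ and
$W\pm W'$ are conformal. Moreover $T+T'+W+W'$ and $T-T'+W-W'$ are conformal
and orthogonal to each other. Hence
$$
b(T+T')+b(T-T')=b(2T+2W)-b(W+W')-b(W-W'),
$$
and the claim follows.

Clearly $G$ is real homogeneous, $|G(T)|\le K\|T\|$, and $G(T)=b(T)$ if $T$
is conformal. Let $T_1,T_2\in D^2$ be orthogonal, and choose $T'\in\xi_3D$ so
that $T_1+T_2+T'$ is conformal. Computing $G(T_1)$ once with $T_2+T'$ and
once with $T_2-T'$ gives
$$
G(T_1+T_2)+G(T_1-T_2)=2G(T_1).
$$
Exchange $T_1$ and $T_2$ and add. We obtain $G(T_1+T_2)=G(T_1)+G(T_2)$.

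It remains to pass from orthogonal additivity to additivity, which is done as
usual for Hilbert modules (compare \cite{ITY}). Put $G_j(a)=G(\xi_ja)$, so
that $L=G_1$. The columns $\xi_1a\pm\xi_2a$ and $\xi_1a'\mp\xi_2a'$ are
orthogonal. Therefore
$$
G_1(a+a')\pm G_2(a-a')=G_1(a)+G_1(a')\pm\big(G_2(a)-G_2(a')\big).
$$
The sum of these two identities shows that $L$ is additive.
\end{proof}

\begin{lemma}\label{offdiagonal}
Let $B$ be a $C^*$-algebra and $\rho$ a quasi-linear functional on $M_7(B)$.
Then $\psi(k)=\rho\big(k\otimes(e_{17}+e_{71})\big)$ is linear on $B_\sa$.
\end{lemma}

\begin{proof}
Assume $\|\rho\|\le1$, and let $D$ be the unitization of $B$. Fix
$k\in B_\sa$ and a unitary $v\in D$. Put $z_0=\xi_7v$ and
$$
b(z)=\rho(zkz_0^*+z_0kz^*),\qquad z\in D^6 .
$$
If $z_1,z_2\in D^6$ are orthogonal and $z_1^*z_1=z_2^*z_2=1$, the linear map
$(h_{ij})\mapsto\sum_{i,j=0}^2h_{ij}z_ikz_j^*$ takes commuting self-adjoint
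scalar matrices to commuting self-adjoint elements of $M_7(B)$. By (a) its
composite with $\rho$ is linear. Thus Lemma \ref{conformal} applies to $b$,
with $K=\|k\|$.

A first consequence is that
$\rho(ukv^*\otimes e_{17}+vku^*\otimes e_{71})$ is $\|k\|$-Lipschitz in the
unitary $u$. By symmetry the same is true in $v$. Hence
\begin{equation}\label{lip}
|\psi(gkg^*)-\psi(k)|\le2\|k\|\,\|g-1\|
\end{equation}
for all unitaries $g\in D$.

Now take $v=1$, and write $L_k$ for the functional (\ref{L}), so that
$\psi(k)=L_k(1)$. The formula shows that $L_k(a)$ is linear in $k$ as $k$
ranges over a commutative subalgebra. If $ak=0$, then
$(c-a^*a)^{1/2}k=c^{1/2}k$. The two terms of (\ref{L}) then cancel, so
$L_k(a)=0$. Let $m\in B$ be a positive contraction which is a unit for $k$.
We apply (c) to the complexification of $(a,k')\mapsto L_{k'}(a)$ on the
commutative algebra $C^*(k,m)$, and get $L_m(mk)=L_{km}(m)$. Since also
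$L_k(1-m)=0$, this reads
\begin{equation}\label{unit}
\psi(k)=L_m(k)\quad\text{whenever } mk=k .
\end{equation}

Finally let $k_1+k_2+k_3=0$, where the $k_i$ are self-adjoint contractions,
and let $\eps>0$. Put $k_i'=(k_i-\eps)_+-(-k_i-\eps)_+$. This element
commutes with $k_i$, so $|\psi(k_i)-\psi(k_i')|\le\eps$. Let $y=\sum|k_i|$.
Apply Lemma \ref{move}(2) in $D$ to $k_i'$, with $e=f_\eps(|k_i|)$,
$e'=f_{\eps/2}(|k_i|)$ and $m=f_{2\eta}(y)$. For small $\eta$ we obtain
unitaries $g_i$ with $\|g_i-1\|\le\eps$ such that $f_\eta(y)$ is a unit for
all three elements $k_i''=g_ik_i'g_i^*$. By (\ref{unit}),
$$
\Big|\sum\psi(k_i'')\Big|\le\Big\|\sum k_i''\Big\|\le9\eps .
$$
Together with (\ref{lip}) this gives $|\sum\psi(k_i)|\le18\eps$. As $\psi$ is
homogeneous, it is linear.
\end{proof}

\begin{lemma}\label{local}
Let $\rho$ be a quasi-linear functional on $M_{14}(B)$, and identify $B$ with
$B\otimes e_{11}$. There is a bounded hermitian linear functional $\ph_B$ on
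$B$ such that, for all $v,w\in B$,
$$
\Delta_\rho(w)=\ph_B(ww^*-w^*w)\quad\text{and}\quad
\omega_\rho(v,w)=\ph_B(vw-wv).
$$
\end{lemma}

\begin{proof}
Write $M_{14}(B)=M_7(B')$ with $B'=M_2(B)$, and let $\rho'$ be the
restriction of $\rho$ to the corner $B'$. Let $u$ be a unitary in the
unitization of $B'$. There is a unitary, independent of $k$, that conjugates
$k\otimes(e_{17}+e_{71})$ to $uku^*\otimes e_{11}-k\otimes e_{77}$. By Lemma
\ref{offdiagonal}, the function $\rho'(uku^*)-\rho(k\otimes e_{77})$ is
linear in $k\in B'_\sa$. Comparing with $u=1$, we see that $\rho'-\rho'^u$ is
linear.

These functionals form a bounded subset of the dual of $B'$. It is preserved
by the isometries $\lambda\mapsto\lambda^u+(\rho'-\rho'^u)$. By (b) there is
a common fixed point $\ph$, which we may replace by its hermitian part. Then
$\tau=\rho'-\ph$ is unitarily invariant.

Let $x\in B'$ satisfy $x^2=0$, and let $x=v|x|$ be its polar decomposition in
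the bidual. The element $x'=vf_\eps(x^*x)$ lies in $B'$, and
$\exp\big(\frac\pi2(x'-x'^*)\big)$ conjugates $(x^*x-\eps)_+$ to
$(xx^*-\eps)_+$. Since $\tau$ is continuous on each commutative subalgebra,
$\tau(x^*x)=\tau(xx^*)$. For $w\in B$ apply this to $x=w\otimes e_{12}$ and
to $x=|w|\otimes e_{12}$. We find $\tau(ww^*)=\tau(w^*w)$. This is the first
identity, with $\ph_B=\ph|_B$, and the second follows by polarization.
\end{proof}

\section{Quasi-states on algebras with a full matrix cone}\label{scone}

An element or a subset of $A$ is {\it full} if it lies in no proper closed
ideal. A {\it full matrix cone of size $n$} in $A$ is a $*$-homomorphism
$C_0(0,1]\otimes M_n(\C)\to A$ with full image. Its restriction to a corner
is a full cone of smaller size. In this section we assume that $A$ has a full
matrix cone of size
$$
1094=2\,(1+7\cdot78).
$$
We have made no attempt to lower this number.

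Write the cone as $\theta:C_0(0,1]\otimes M_2\otimes M_{547}\to A$. Index the
rows of $M_{547}$ by $0$ and by seven blocks of $78$ indices each, and let
$P_1,\dots,P_7$ be the diagonal projections of these blocks. As $A$ is
unital, we can fix $\gamma>0$ such that the first of the elements
$$
s=\theta(f_\gamma\otimes e_{11}\otimes e_{00}),\quad
s'=\theta(f_{\gamma/2}\otimes e_{11}\otimes e_{00}),\quad
s''=\theta(f_{\gamma/4}\otimes e_{11}\otimes e_{00})
$$
is full. Put
$$
H_0=\her(s''),\qquad
H=\her\big(\theta(f_{\gamma/4}\otimes1\otimes e_{00})\big)\simeq M_2(H_0),
$$
and, for $1\le i\le7$,
$$
r=\theta(f_{\gamma/8}\otimes1\otimes e_{00}),\quad
R_i=\theta(f_{\gamma/8}\otimes1\otimes P_i),\quad
q_i=\theta(f_{\gamma/16}\otimes1\otimes P_i).
$$
Let $q_0=1-q_1-\dots-q_7$. Then $R_iq_i=R_i$, and $R_iq_j=0$ for all
$j\ne i$. Define
$$
A_i=\{w\in A:R_iw=wR_i=0\},\qquad 1\le i\le7 .
$$
We call an element {\it thin} if it has the form $arb$ with $a,b\in A$. Left
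and right multiples of thin elements are thin, and so are their adjoints. The
elements of $H$ are thin and lie in every $A_i$.

\begin{lemma}\label{three}
Any three thin elements of the same $A_i$ lie in a $C^*$-subalgebra $B$ whose
inclusion extends to a $*$-homomorphism $M_{14}(B)\to A$. In particular the
conclusion of Lemma \ref{local} holds on $B$, for every quasi-linear
functional on $A$.
\end{lemma}

\begin{proof}
Let $w_1,w_2,w_3$ be the elements. Put $y=\sum(w_jw_j^*+w_j^*w_j)$ and
$B=\her(y)$. If $w=arb$, then $ww^*=VV^*$ with
$V=a(rbb^*r)^{1/2}\in\overline{Ar}$. So $y=\sum_{l=1}^6V_lV_l^*$ with
$V_l\in\overline{Ar}$. Let
$E_{\alpha\beta}=\theta^{**}(1\otimes1\otimes e_{\alpha\beta})$, and note
that $\overline{Ar}E_{0\alpha}\subset A$. If $\alpha_1,\dots,\alpha_6$ are
distinct indices of the $i$-th block, then $v=\sum V_lE_{0\alpha_l}$
satisfies $vv^*=y$ and $v^*v\in\her(R_i)$.

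Thirteen disjoint sextuples of indices give $v_2,\dots,v_{14}$. Together with
$v_1=y^{1/2}$ they satisfy $v_lv_l^*=y$, and the elements $v_l^*v_l$ are
pairwise orthogonal. Let $v_l=y^{1/2}u_l$ be the polar decompositions in
$A^{**}$. The required map is $b\otimes e_{lm}\mapsto u_l^*bu_m$.
\end{proof}

Call a unitary {\it elementary} if it equals
$\exp\big(\sqrt{-1}\,(q_jhq_k+q_khq_j)\big)$ for some $h\in A_\sa$ and
$0\le j,k\le7$. Such a unitary $g$ satisfies $g-1\in A_i$ for at least five
values of $i$. The product of these exponentials over all pairs $(j,k)$ is a
smooth function of $h$, with derivative $h\mapsto2\sqrt{-1}\,h$ at $0$. By
the inverse function theorem, every element of $U_0(A)$ is a product of
elementary unitaries.

\begin{lemma}\label{glue}
For every quasi-linear functional $\rho$ on $A$ there is a bounded hermitian
linear functional $\ph$ such that $\tau_0=\rho-\ph$ satisfies
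$$
\tau_0(ww^*)=\tau_0(w^*w)\quad\text{and}\quad\tau_0(gkg^*)=\tau_0(k)
$$
for all $w\in H$, $k\in H_\sa$ and $g\in U_0(A)$.
\end{lemma}

\begin{proof}
Since $r$ is full, $1=\sum_lt_l$ for finitely many thin elements $t_l$. For
$\alpha=(j,l,k)$ put $\pi_\alpha(v)=q_jt_lvq_k$. These linear maps add up to
the identity. Each $\pi_\alpha(v)$ is thin, and lies in $A_i$ for all
$i\notin\{j,k\}$. Define
$$
\Omega_\rho(v,w)=\sum_{\alpha,\beta}
\omega_\rho\big(\pi_\alpha(v),\pi_\beta(w)\big).
$$
By Lemma \ref{three} each summand is bilinear, and by (\ref{omega}) it is
bounded. We claim that
\begin{equation}\label{agree}
\Omega_\rho(v,w)=\omega_\rho(v,w)\quad
\text{if $v$ and $w$ are thin elements of the same $A_i$.}
\end{equation}
Write $\beta=(j',l',k')$, and sum first over $l$. All partial sums
$q_j(t_1+\dots+t_l)vq_k$ are thin, because $v$ is. Like $\pi_\beta(w)$, they
lie in $A_{i'}$ for any $i'\notin\{j,k,j',k'\}$. So Lemma \ref{three} allows
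us to add the terms one at a time. The same applies to $l'$, and we are left
with $\sum\omega_\rho(q_jvq_k,q_{j'}wq_{k'})$. Now sum successively over
$j,k,j',k'$. The partial sums are again thin, and this time they lie in
$A_i$. This proves (\ref{agree}).

Any three elements $\pi_\alpha(u)$, $\pi_\beta(v)$, $\pi_{\beta'}(w)$ lie in
a common $A_i$, since together they exclude at most six indices. Their
products are thin. By (\ref{agree}) and Lemma \ref{three}, the identity
$$
\Omega_\rho(uv,w)=\Omega_\rho(u,vw)+\Omega_\rho(v,wu)
$$
holds for such triples. Being trilinear, it holds on all of $A$. It says that
$v\mapsto\Omega_\rho(v,\cdot)$ is a derivation $A\to A^*$. By (b) there is
$\ph\in A^*$ with $\Omega_\rho(v,w)=\ph(vw-wv)$.

Next we show that the construction commutes with conjugation:
\begin{equation}\label{equivariant}
\Omega_{\rho^g}(v,w)=\Omega_\rho(gvg^*,gwg^*)\quad\text{for all }g\in U_0(A).
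\end{equation}
The unitaries for which this holds for every $\rho$ form a group, so we may
assume that $g$ is elementary. Conjugation by $g$ then preserves thinness and
five of the $A_i$. Every pair $\pi_\alpha(v),\pi_\beta(w)$ lies in one of
these five. By (\ref{agree}) and (\ref{omega}) the two sides of
(\ref{equivariant}) agree on such pairs, hence everywhere.

It follows from (\ref{agree}) and (\ref{equivariant}) that
$\Delta_{\rho^g}(w)=\ph^g(ww^*-w^*w)$ for all $g\in U_0(A)$ and all thin $w$
that lie in some $A_i$. The left-hand side is real, so we may replace $\ph$
by its hermitian part. For these $g$ and $w$ we then have
$$
\tau_0^g(ww^*)=\tau_0^g(w^*w).
$$
Taking $g=1$ gives the first assertion. For $k\in H_+$ and an elementary
unitary $g'$, take $w=g'k^{1/2}$. We get $\tau_0^{gg'}(k)=\tau_0^g(k)$, and
the second assertion follows by induction on the number of elementary
factors.
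\end{proof}

\begin{lemma}\label{model}
Let $\rho$ be a quasi-state on $A$. There are a bounded hermitian linear
functional $\ph$ and a $2$-quasitrace $\tau$ on $A$ such that $\rho=\ph+\tau$
on the self-adjoint part of $gH_0g^*$, for every $g\in U_0(A)$.
\end{lemma}

\begin{proof}
Take $\ph$ and $\tau_0$ from Lemma \ref{glue}. We first correct them by a
trace. Let $k\in H$ with $0\le k\le1$. Since $\rho$ is positive,
$\tau_0(k)\ge-|\ph|(gkg^*)$ for all $g\in U_0(A)$. Every unitary of $A^{**}$
is an exponential, so by Kaplansky's density theorem the inequality holds for
all unitaries $g$ of $A^{**}$.

Split $A^{**}$ into its finite and its properly infinite summand. Let $E$ be
the centre-valued trace on the first, extended by zero to the second. Then
$T=|\ph|\circ E$ is a bounded trace. On the finite summand, the infimum of
$|\ph|(gkg^*)$ is at most $T(k)$ by Dixmier's approximation theorem. As for
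the other summand, we have $k\le p=[r]$, and $p$ is equivalent to a
subprojection of $1-p$. There $1-p$ is thus properly infinite, and contains
infinitely many pairwise orthogonal projections equivalent to $p$. Each of
them is a unitary conjugate of $p$, so the infimum on this summand is $0$.
Hence $\tau_0(k)\ge-T(k)$. After replacing $\ph$ by $\ph-T$, we may assume
that $\tau_0$ is positive on $H$.

Now $\tau_0$ is a quasitrace on $H\simeq M_2(H_0)$, so its restriction to
$H_0$ is a $2$-quasitrace. As $s$ is full, $1=\sum_{j=1}^nx_j^*x_j$ with
$x_j\in s^{1/2}A$. The map $\iota(a)=(x_jax_l^*)_{j,l}$ is a
$*$-homomorphism $A\to M_n(H_0)$. By (d) we may extend $\tau_0|_{H_0}$ to a
quasitrace $\tilde\tau$ on $M_{2n}(H_0)$. Then $\tau=\tilde\tau\circ\iota$ is
a $2$-quasitrace on $A$. For positive $k\in H_0$, the column $W=(x_jk^{1/2})_j$
has entries in $H_0$, and $WW^*=\iota(k)$, $W^*W=k$. Thus $\tau=\tau_0$ on
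$H_0$. Both functionals are constant on the $U_0(A)$-orbit of $k$, and the
lemma follows.
\end{proof}

\begin{theorem}\label{main}
Let $A$ be a unital $C^*$-algebra with a full matrix cone of size $1094$.
Every quasi-state $\rho$ on $A$ has the form
$$
\rho=\ph+\tau,
$$
where $\ph$ is a bounded hermitian linear functional and $\tau$ is a
$2$-quasitrace. In particular, all quasi-states on $A$ are linear if and only
if all $2$-quasitraces on $A$ are linear.
\end{theorem}

\begin{proof}
Take $\ph$ and $\tau$ from Lemma \ref{model}, and put $\sigma=\rho-\ph-\tau$.
This quasi-linear functional vanishes on all $U_0(A)$-conjugates of $H_0$. It
is continuous on each commutative subalgebra, so
\begin{equation}\label{vanish}
\sigma(c)=0\quad\text{whenever } c\prec s''.
\end{equation}
We shall show that $\sigma$ is positive and that $\sigma(1)=0$. This forces
$\sigma=0$.

Since $s$ is full and $U_0(A)$ spans $A$, there are $g_1,\dots,g_n\in U_0(A)$
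such that
\begin{equation}\label{cover}
\sum_jg_jsg_j^*\quad\text{is invertible.}
\end{equation}

{\it Step 1: exhaustion by orthogonal sums.} Let $\cO$ be the set of finite
sums of pairwise orthogonal positive elements $c\prec s$. By (\ref{vanish}),
$\sigma(f_\eta(a))=0$ for all $a\in\cO$ and $\eta>0$. Put $\mu=|\ph|+\tau$,
and for $y\ge0$
$$
\nu(y)=\lim_{\eta\to0}\mu(f_\eta(y))=|\ph|([y])+d_\tau(y).
$$
This number depends only on $\her(y)$, and increases with it. We claim that
\begin{equation}\label{exhaust}
\nu(y)=\sup\{\nu(a):a\in\cO\cap\her(y)\}.
\end{equation}

Let $a\in\cO$, $b\prec s$ and $b'\ge0$. Set
$$
a_\eta=(a-\eta)_++\big(1-f_\eta(a)\big)\,b\,\big(1-f_\eta(a)\big).
$$
The two summands are orthogonal, and the second is $\prec s$ by Lemma
\ref{prec}. So $a_\eta\in\cO\cap\her(a+b)$. Moreover
\begin{equation}\label{step}
\lim_{\eta\to0}\nu(a_\eta+b')=\nu(a+b+b').
\end{equation}
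Only the lower bound needs proof, and we check it for the two terms of $\nu$
separately. The bounded family $a_\eta+b'$ converges strongly in $A^{**}$ to
$$
x=a+(1-[a])b(1-[a])+b',
$$
whose support is $[a+b+b']$. For each $\eps>0$ we have
$|\ph|([a_\eta+b'])\ge|\ph|(f_\eps(a_\eta+b'))$, and the latter tends to
$|\ph|(f_\eps(x))$. Letting $\eps\to0$ settles the first term. For the second
put $p_\eta=a(1-f_{4\eta}(a))$. Then $d_\tau(p_\eta)$ is the mass of the
interval $(0,4\eta)$ for a finite measure, so it tends to $0$. Since
$\her(a_\eta+b'+p_\eta)=\her(a+b+b')$, the subadditivity of $d_\tau$ completes
the proof of (\ref{step}).

Now put $b_j=yg_jsg_j^*y$. By Lemma \ref{prec}(3) we have $b_j\prec s$, and
$\her(\sum b_j)=\her(y)$ by (\ref{cover}). Given $\eps>0$, start from
$a^{(0)}=0$ and use (\ref{step}) to choose successively
$a^{(j)}\in\cO\cap\her(y)$ such that
$$
\nu\big(a^{(j)}+b_{j+1}+\dots+b_n\big)>\nu(y)-\eps .
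$$
The case $j=n$ proves (\ref{exhaust}).

{\it Step 2: $\sigma$ is positive.} Let $h\ge0$. On $C^*(1,h)$ the
functionals $\sigma$ and $\mu$ are given by finite measures $m_\sigma$ and
$m_\mu$ on the spectrum of $h$, the first of them signed. Let $t>0$, and let
$u=f(h)$ where $f$ is continuous, $0\le f\le1$, and $f=1$ on $[t,\infty)$.
If $a\in\cO\cap\her((h-t)_+)$ and $k=f_\eta(a)$, then $u$ is a unit for $k$.
So $u$ and $k$ commute, and $u-k\ge0$. Because $\rho$ is positive,
$$
\sigma(u)=\sigma(u-k)\ge-\mu(u-k)=\mu(k)-\mu(u).
$$
By (\ref{exhaust}) the supremum of $\mu(k)$ is $m_\mu((t,\infty))$. Letting
$f$ decrease to the indicator function of $[t,\infty)$, we obtain
$m_\sigma([t,\infty))\ge-m_\mu(\{t\})$. The right-hand side is zero for all
but countably many $t$. Hence
$$
\sigma(h)=\int_0^\infty m_\sigma([t,\infty))\,dt\ge0 .
$$

{\it Step 3: $\sigma(1)=0$.} Let
$$
\cN=\{y\in A_+:\sigma(gyg^*)=0\text{ for all }g\in U_0(A)\}.
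$$
This set contains the positive elements of $H_0$, and is closed under
orthogonal sums. If $y\in\cN$, then $f_\eta(y)\in\cN$ by Step 2. For the same
reason $\cN$ contains every positive element that has $f_\eta(y)$ as a unit.
By Lemma \ref{prec}(1), therefore, $y'\prec y$ implies $(y'-\eps)_+\in\cN$
for all $\eps>0$, and so $y'\in\cN$.

Put $y=1-s''$ and $w_j=yg_js^{1/2}$. Then $w_js'=w_j$ and $s'w_j=0$, so that
$w_j^2=0$. We prove by induction that $a_j=\sum_{l\le j}w_lw_l^*$ lies in
$\cN$. Suppose that $a_{j-1}$ does. The element $w_j^*w_j\in H_0$ is
orthogonal to $a_{j-1}$, so $a_{j-1}+w_j^*w_j\in\cN$. The element
$$
z=(1-s')(1+w_j)\in\GLb_0(A)
$$
satisfies $za_{j-1}=a_{j-1}$ and $zw_j^*=w_jw_j^*$. Thus
$$
z(a_{j-1}+w_j^*w_j)z^*=a_{j-1}+(w_jw_j^*)^2 .
$$
By Lemma \ref{prec}(3) this element lies in $\cN$. The hereditary subalgebra
that it generates contains $a_j$, so $a_j\in\cN$.

By (\ref{cover}) we have $y\in\her(a_n)$, and hence $y\in\cN$. Therefore
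$\sigma(1)=\sigma(y)+\sigma(s'')=0$. This proves the decomposition. The last
assertion follows, since a non-zero $2$-quasitrace is a multiple of a
quasi-state.
\end{proof}

The hypothesis of the Theorem is a mild one. It passes from $A$ to every
$C^*$-algebra that receives a unital $*$-homomorphism from $A$.

\begin{remark}\label{continuity}
By (d), a $2$-quasitrace satisfies $|\tau(h)-\tau(h')|\le\tau(1)\|h-h'\|$.
Under the hypothesis of the Theorem every quasi-state is therefore Lipschitz
for the norm. If $\ph+\tau=\ph'+\tau'$ are two decompositions, then
$\ph-\ph'$ vanishes on commutators. So $\ph$ is unique up to a tracial
functional. We do not claim that it is positive.
\end{remark}

\begin{example}\label{matrices}
The Theorem applies to $M_n(B)$ for every unital $B$ and every $n\ge1094$.
By \cite{O} there is a unital $B$ that has a normalized $2$-quasitrace but no
tracial state. The same is then true of $M_n(B)$, so the term $\tau$ cannot
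be dropped.
\end{example}

\begin{example}
Suppose that the unit of $A$ is properly infinite. Any $n$ isometries with
orthogonal ranges give a full copy of $M_n(\C)$, hence a full cone of size
$n$. There is no non-zero quasitrace on $A$. Thus every quasi-state on $A$ is
linear, whether or not $A$ is exact.
\end{example}

\section{The simple case. Applications to exact algebras}\label{ssimple}

We need two more known results. The first is Glimm's lemma: a $C^*$-algebra
with an irreducible representation of dimension at least $n$ receives a
non-zero $*$-homomorphism from $C_0(0,1]\otimes M_n(\C)$ (see
\cite[Proposition 4.10]{KiR}). The second is Haagerup's theorem that the
$2$-quasitraces on a unital exact $C^*$-algebra are linear \cite{H2}.

\begin{theorem}\label{simple}
Let $A$ be a simple unital $C^*$-algebra which is not isomorphic to
$M_2(\C)$. Every quasi-state on $A$ is the sum of a bounded linear functional
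and a $2$-quasitrace. If $A$ is exact, every quasi-state on $A$ is the
restriction of a state.
\end{theorem}

\begin{proof}
If $A$ is finite dimensional this is Gleason's theorem. Otherwise all
irreducible representations of $A$ are infinite dimensional. Glimm's lemma
gives a non-zero matrix cone of size $1094$, which is full because $A$ is
simple. Now apply Theorem \ref{main} and, in the exact case, Haagerup's
theorem.
\end{proof}

Thus Gleason's theorem holds for every infinite dimensional simple unital
nuclear $C^*$-algebra. This includes the crossed products of infinite compact
metric spaces by minimal homeomorphisms, Villadsen's algebras with
perforation \cite{V}, and R\o rdam's nuclear algebra with a finite and an
infinite projection \cite{R2}. It also holds for the reduced $C^*$-algebra of
any exact $C^*$-simple group. By the observation that follows Theorem
\ref{main}, it holds as well for every unital exact $C^*$-algebra that
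contains an infinite dimensional simple $C^*$-algebra with the same unit.

\begin{remark}\label{limits}
Theorem \ref{main} is false without some hypothesis. The algebra $M_2(\C)$
has discontinuous quasi-states. So does every algebra that has it as a
quotient, and by Remark \ref{continuity} these admit no decomposition. A full
cone of size $1094$ rules out all non-zero representations of smaller
dimension. We have not decided whether the decomposition holds for every
unital $C^*$-algebra without irreducible representations of dimension one or
two. Such an algebra has non-zero cones of size three in every ideal and
quotient, but our proofs of Lemma \ref{glue} and of Step 3 use a single large
cone that is full.
\end{remark}

\end{document}
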